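\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Immortal Ricci flows and Einstein metrics\\ with non-abelian symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract:}
\end{center}
We prove that the Ricci flow of a complete metric of bounded curvature, invariant under a compact connected non-abelian Lie group, becomes singular in finite time unless the manifold has exactly one end and this end carries the fundamental group. There is no restriction on the dimension, the cohomogeneity or the shape of the initial metric. We then solve the existence problem for complete invariant Einstein metrics on non-compact cohomogeneity one manifolds of compact connected groups: such a metric exists if and only if the action has a singular orbit or the group is abelian. For non-abelian groups, a singular orbit is also necessary and sufficient for the existence of an invariant expanding gradient Ricci soliton, and of an invariant immortal Ricci flow with bounded Ricci curvature.

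\section{Introduction}

A Ricci flow $\partial_t g=-2\Ric(g)$ is called immortal if it exists for all $t\geq0$. The basic examples come from gradient Ricci solitons, that is, from solutions of
\begin{equation}\label{eq_soliton}
\Ric(g)+\nabla^2f=\lambda g,
\end{equation}
which are steady ($\lambda=0$) or expanding ($\lambda<0$). Einstein metrics are the solutions with constant potential $f$. Many known non-compact examples were found by imposing a group of symmetries, so it is natural to ask which actions can occur. Throughout, manifolds are connected and have no boundary.

The best studied actions have cohomogeneity one, in which case (\ref{eq_soliton}) is a system of ODEs. The systematic study of such Einstein metrics began with B\'erard-Bergery \cite{BB82}. Complete Einstein metrics and expanders have since been constructed on many vector bundles, for instance by B\"ohm \cite{Boh99}, Dancer and Wang \cite{DW09}, Buzano, Dancer, Gallaugher and Wang \cite{BDGW15}, Wink \cite{Win17} and Donovan \cite{Don25}. Each construction uses a special form of the principal orbit: a product of Einstein manifolds, a space with two isotropy summands, or a quotient of $\SU$ on which the metric can be diagonalized. Local solutions near a singular orbit were found in \cite{EW00,Buz11,VZ24} under a weaker condition on the isotropy representation. Verdiani and Ziller \cite{VZ24} point to examples of, and obstructions to, complete solutions as the next problem. We settle the existence question on non-compact manifolds.

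\begin{theorem}\label{thm_class}
Let a compact connected Lie group $G$ act effectively and with cohomogeneity one on a non-compact manifold $M$. If $G$ is abelian, then $M$ has a complete invariant flat metric. Otherwise, the following are equivalent:
\begin{enumerate}
\item the action has a singular orbit;
\item $M$ has a complete invariant Einstein metric;
\item $M$ has a complete invariant expanding gradient Ricci soliton;
\item $M$ has a complete invariant immortal Ricci flow whose Ricci curvature is bounded on bounded time intervals.
\end{enumerate}
\end{theorem}

\renewcommand{\arraystretch}{1.3}
\begin{table}[h!]
\begin{center}
\begin{tabular}{||c|c||c|c||}
\hline
$M$ & Non-principal orbit & $G$ abelian & $G$ non-abelian\\
\hline\hline
$G/H\times\R$ & none & yes & no\\
\hline
$G\times_KV$, $\dim V=1$ & exceptional & yes & no\\
\hline
$G\times_KV$, $\dim V\geq2$ & singular & yes & yes\\
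\hline
\end{tabular}
\caption{Existence of complete invariant Einstein metrics.}\label{tab}
\end{center}
\end{table}

The negative entries of Table \ref{tab} concern manifolds which, up to a double cover, have two ends. Einstein manifolds can have two ends, as is shown by $ds^2+\cosh^2(s)\,g_N$ for a closed hyperbolic manifold $N$. The usual theorems that exclude this behaviour need a curvature inequality. Witten and Yau \cite{WY99} and Cai and Galloway \cite{CG99} assume that the conformal infinity has non-negative scalar curvature, and Munteanu and Wang \cite{MW12} assume a sharp lower scalar curvature bound for expanders. Rajan \cite{Raj25} excludes doubly warped Einstein metrics on $\R\times\mathbb S^2\times\mathbb S^1$.

For the Ricci flow itself, necks are known to pinch for suitable warped products, by work of Simon \cite{Sim00} and of Angenent and Knopf \cite{AK04}, and for suitable warped Berger metrics \cite{IKS16}. On closed $3$-manifolds the topology alone can force a singularity \cite{Per03}, through the Gauss--Bonnet theorem on minimal surfaces. Our main analytic result gives a topological criterion for singularity formation in every dimension and cohomogeneity.

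\begin{theorem}\label{thm_flow}
Let a compact connected non-abelian Lie group act effectively on a manifold $M$. Suppose that $M$ has either
\begin{enumerate}
\item[(a)] a complete invariant immortal Ricci flow whose Ricci curvature is bounded on bounded time intervals; or
\item[(b)] a complete invariant steady or expanding gradient Ricci soliton.
\end{enumerate}
Then the complement of every compact set has exactly one unbounded component $E$, and $\pi_1(E)\to\pi_1(M)$ is surjective.
\end{theorem}

A complete metric of bounded curvature has a Ricci flow that continues for as long as the curvature stays bounded \cite{Shi89}, and this flow preserves isometries \cite{CZ06}. This gives the following.

\begin{corollary}\label{cor_sing}
Let a compact connected non-abelian Lie group act effectively on $M$. If $M$ has more than one end, or has an end that does not carry $\pi_1(M)$, then the curvature of the Ricci flow from every complete invariant metric of bounded curvature blows up in finite time.
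\end{corollary}

\begin{remark}
The initial neck may be arbitrarily thick, the ends may open up exponentially, and the action may have fixed points. The flat cylinders $\mathbb T^n\times\R$ show that the group must be non-abelian. We make no claim about the type or the location of the first singularity.
\end{remark}

The proof of Theorem \ref{thm_flow} follows the neck as the zero set of a solution $h$ to an equation of Allen--Cahn type along the flow. If $\phi$ is the length of the longest unit action field of $\SU$, then $\phi\cos h$ and $\phi|\nabla h|$ are bounded by the solution of a planar ODE that reaches zero in finite time. The second quantity is the norm of $dh$ in the metric $\phi^{-2}g$. This is the analogue of the optical metric of a static spacetime, whose comparison geometry \cite{BF23} is related to topological censorship \cite{GSWW99}. The use of the longest direction is familiar from homogeneous Ricci flows \cite{Boh15}.

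The existence part of Theorem \ref{thm_class} does not need a compact group, or any assumption on the isotropy representation.

\begin{theorem}\label{thm_exist}
Let $K$ be a compact subgroup of a Lie group $G$. Let $V$ be an orthogonal representation of $K$ with $\dim V\geq2$, such that $K$ is transitive on the unit sphere. Then $M=G\times_KV$ has a complete invariant asymptotically hyperbolic Einstein metric, and a complete invariant asymptotically conical expanding gradient Ricci soliton.
\end{theorem}

\begin{remark}
Let $\dim M=n+1$ and $\lambda=-1$, and write the metric as $ds^2+g_s$ on the principal orbits. The asymptotic statements mean that $e^{-2s/\sqrt n}g_s$, respectively $s^{-2}g_s$, converges to an invariant metric as $s\to\infty$.
\end{remark}

We obtain these metrics by perturbing a degenerate solution whose singular orbit is infinitely large, and showing that its end is stable. This technique was used by Donovan \cite{Don25} for $\SU$ actions on the line bundles over $\mathbb{CP}^1$. For general groups we also need local solutions that converge to the degenerate one. We construct them with DeTurck's gauge \cite{DeT83}, imposing the gauge condition on the boundary as in \cite{And08}.

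In \S2 we recall the cohomogeneity one equations and set up the degeneration. The local solutions are constructed in \S3, and Theorem \ref{thm_exist} is proven in \S4. In \S5 we prove Theorem \ref{thm_flow}, independently of \S\S2--4, and deduce Theorem \ref{thm_class}.

\section{Cohomogeneity one group actions}

Let a compact connected group $G$ act effectively and with cohomogeneity one on a non-compact manifold $M$, with principal stabilizer $H$. By \cite{Mos57}, $M$ is equivariantly diffeomorphic to $G/H\times\R$ or to $G\times_KV$, where $K/H$ is the unit sphere of $V$. The orbit $G/K$ is singular if $\dim V\geq2$. If $\dim V=1$, then $G\times_HV=G/H\times\R$ is an equivariant double cover of $M$. If $G$ is a torus $\mathbb T^n$, then $H$ is trivial and $M$ is one of $\mathbb T^n\times\R$, $(\mathbb T^n\times\R)/\mathbb Z_2$ and $\mathbb T^{n-1}\times\R^2$. Each of these has a complete invariant flat metric.

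Until the end of \S4 we work in the setting of Theorem \ref{thm_exist}. Put $k=\dim G/K$, $q=\dim V-1\geq1$ and $n=k+q$. If $k=0$, then $M=V$, and we take the hyperbolic metric and the Gaussian expander. We therefore assume that $k\geq1$.

Choose an $\mathrm{Ad}_K$-invariant splitting $\mathfrak g=\fk\oplus\fm$ and an $\mathrm{Ad}_K$-invariant inner product $g_\fm$ on $\fm$. Choose also an $\mathrm{Ad}_H$-invariant splitting $\fk=\mathfrak h\oplus\fp$, and set $\fn=\fp\oplus\fm$. For $\eps\neq0$, define
\[
T_\eps=\mathrm{id}_\fk\oplus\eps\,\mathrm{id}_\fm,\qquad [X,Y]_\eps=T_\eps^{-1}[T_\eps X,T_\eps Y].
\]
This bracket is polynomial in $\eps$. At $\eps=0$ it is the bracket of $K\ltimes\fm$, with $\fm$ abelian, and this group acts on $\fm\times V$. Statements with $\eps=0$ refer to this action. For $\eps\neq0$ we identify $Y\in\fn$ with the action field of $T_\eps Y$. Thus, for a fixed inner product on $\fn$, the singular orbit becomes large as $\eps\to0$.

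Near a principal orbit, an invariant metric has the form $ds^2+g_s$, where $g_s$ is an $\mathrm{Ad}_H$-invariant inner product on $\fn$. Let $L$ be the shape operator and $r$ the Ricci endomorphism of the orbit, and put $\xi=\tr L-f'$. With $\lambda=-1$, equation (\ref{eq_soliton}) consists of the system
\begin{equation}\label{eq_ODE}
g_s'=2g_sL,\qquad L'=-\xi L+r+I,\qquad \xi'=1-\tr L^2,
\end{equation}
and the condition $\Ric(\partial_s,\fn)=0$; see \cite{DW11}.

Let $\mu:\fn\times\fn\to\fn$ be the $\fn$-component of $[\cdot,\cdot]_\eps$, and let $B$ be the restriction to $\fn$ of the Killing form of $[\cdot,\cdot]_\eps$. By Corollary 7.38 of \cite{Bes87}, the Ricci tensor of the orbit is $-B/2$ plus a universal quadratic expression in $\mu$, contracted with $g_s$. Hence (\ref{eq_ODE}) is analytic in the unknowns and in $\eps$. Moreover, there is a constant $c_n$ such that
\begin{equation}\label{eq_kappa}
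|r|\leq\kappa,\qquad\text{where}\quad \kappa:=c_n\big(|\mu|_{g_s}^2+|B|_{g_s}\big).
\end{equation}
The tensor $\mu$ has two lower indices and one upper index, and $B$ has two lower indices. Differentiating their norms shows that, for $\ell>0$,
\begin{equation}\label{eq_decay}
|L-\ell I|\leq\frac{\ell}{12}\quad\text{implies}\quad\kappa'\leq-\frac32\ell\kappa.
\end{equation}

\begin{lemma}\label{lem_extend}
Let $(g,f)$ be an invariant solution of (\ref{eq_soliton}), with $\lambda=-1$, on a neighbourhood of the disc bundle bounded by a principal orbit $\Sigma$. Suppose that the solution of (\ref{eq_ODE}) with the data induced on $\Sigma$ exists for all larger $s$. Then it extends $(g,f)$ to a complete invariant soliton on $M$. If $f$ is constant near $\Sigma$, then $\xi=\tr L$ on the whole interval of existence, whether or not this interval is infinite.
\end{lemma}

\begin{proof}
The quantities $\Ric(\partial_s,\fn)$ and $\xi-\tr L$ are analytic in $s$, so each vanishes identically if it vanishes near $\Sigma$. The union of the disc bundle and $\Sigma\times[0,\infty)$ is equivariantly diffeomorphic to $M$. The metric is complete because the orbit space is a ray of infinite length.
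\end{proof}

\section{The initial value problem near a large singular orbit}

In this section we find solitons near the singular orbit that depend continuously on $\eps$, including at $\eps=0$. We work on a normal disc, where the equations are elliptic and smoothness at the singular orbit is automatic.

\subsection{Reduction to the normal disc}

Consider the chart $(y,v)\mapsto[\exp(\eps y),v]$ of $M$, where $v\in V$ and $y\in\fm$ is small. Restriction to $y=0$ identifies invariant tensors on $M$ with $K$-equivariant maps from $V$ to the tensors on $\fm\oplus V$. The element $\exp(-\eps y)$ takes a vector $(\dot y,\dot v)$ at $(y,v)$ to the vector
\[
(\theta_\fm,\ \dot v+\theta_\fk\cdot v)\quad\text{at }(0,v),\qquad\text{where}\quad
\theta=\frac{1-e^{-\ad_\eps y}}{\ad_\eps y}\,\dot y\in\fk\oplus\fm .
\]
This linear map is analytic in $(\eps,y,v)$ and is the identity when $\eps=0$. It follows that the natural differential operators on invariant tensors become differential operators on $V$ whose coefficients are smooth in $\eps$. At $\eps=0$ they are the operators for $y$-independent tensors on $\fm\times V$.

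Let $\B\subset V$ be the closed unit ball, and let $\hat g$ be the invariant metric given by the constant map $g_\fm\oplus g_V$. For another invariant metric $g$, let $W^l=g^{ij}(\Gamma_{ij}^l-\hat\Gamma_{ij}^l)$ be the DeTurck vector field, and define
\[
\Phi_{\eps,\lambda}(g,f)=\Big(\Ric+\nabla^2f-\lambda g-\tfrac12\mathcal L_Wg,\ \ \Delta f-|\nabla f|^2+2\lambda f,\ \ W|_{\partial\B},\ \ f|_{\partial\B}\Big).
\]
We take $(g,f)$ equivariant and of class $C^{3,1/2}(\B)$. The first two components of $\Phi$ are then equivariant and of class $C^{1,1/2}(\B)$. The last two lie in finite dimensional spaces, since $K$ is transitive on $\partial\B$. The map $\Phi$ is smooth in all of its arguments, and $\Phi_{0,0}(\hat g,0)=0$.

\begin{lemma}\label{lem_onto}
The derivative of $\Phi_{0,0}$ at $(\hat g,0)$ has a bounded right inverse. The same is true if $K$ is replaced by $\hat K=\mathrm O(\fm)\times\mathrm O(V)$.
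\end{lemma}

\begin{proof}
In terms of Euclidean operators on $V$, the derivative is
\[
(h,\varphi)\mapsto\Big(-\tfrac12\Delta h+\nabla^2\varphi,\ \ \Delta\varphi,\ \ (\dv h-\tfrac12d\tr h)|_{\partial\B},\ \ \varphi|_{\partial\B}\Big).
\]
We can prescribe all components except the third by solving Dirichlet problems, first for $\varphi$ and then for $h$. It remains to realize a given equivariant map $Z:\partial\B\to\fm\oplus V$ as the third component, using a harmonic $h$.

The spherical Laplacian preserves the finite dimensional space of such maps, so $Z$ extends to an equivariant harmonic polynomial. Every harmonic polynomial $z$ on $V$ is $\partial_ip$ for some harmonic polynomial $p$. Indeed, the Laplacian of $\int_0^{v_i}z\,dv_i$ is a polynomial in the other variables, and since $\dim V\geq2$ it can be removed by subtracting a polynomial in those variables.

Use indices $i$ for $V$ and $\alpha$ for $\fm$. Choose harmonic polynomials with $\partial_ip_i=Z_i$ for each $i$ and $\partial_1p_\alpha=Z_\alpha$ for each $\alpha$. Set
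\[
h_{ii}=p_i,\qquad h_{1\alpha}=h_{\alpha1}=p_\alpha,\qquad h_{\alpha\alpha}=-\frac1k\sum_ip_i,
\]
with all other entries zero. Then $h$ is harmonic, $\tr h=0$ and $\dv h=Z$. Averaging over the group makes $h$ equivariant.
\end{proof}

\subsection{Short-time existence}

\begin{lemma}\label{lem_local}
There are two families $(g^\eps,f^\eps)$, $|\eps|<\eps_0$, of invariant solutions of (\ref{eq_soliton}) over $\B$ with $\lambda=-1$. They are smooth in the interior, and:
\begin{itemize}
\item each family is continuous in $\eps$ with respect to the $C^3(\B)$ norm;
\item $(g^0,f^0)$ is $\hat K$-invariant and satisfies $\Delta f^0-|\nabla f^0|^2=2f^0$; and
\item $f^\eps\equiv0$ in the first family, while $f^0<0$ in the second.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Phi_{\eps,\lambda}(g,f)=(0,0,0,-c)$. The tensor $S=\Ric+\nabla^2f-\lambda g$ always satisfies the Bianchi identity
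\[
\dv S-S(\nabla f)-\tfrac12d\tr S=\tfrac12d\big(\Delta f-|\nabla f|^2+2\lambda f\big).
\]
Here the right hand side vanishes and $S=\frac12\mathcal L_Wg$, so
\begin{equation}\label{eq_W}
\Delta W+\Ric(W)-(\mathcal L_Wg)(\nabla f)=0,\qquad W|_{\partial\B}=0 .
\end{equation}
If $(\eps,\lambda,g,f)$ lies in a small neighbourhood $\mathcal U$ of $(0,0,\hat g,0)$, then the linear operator in (\ref{eq_W}) is close to the Euclidean Laplacian as a map $C^{2,1/2}(\B)\to C^{0,1/2}(\B)$. Therefore $W=0$, and $(g,f)$ solves (\ref{eq_soliton}). It is smooth in the interior by elliptic regularity, applied alternately to $f$ and $g$. After shrinking $\mathcal U$, the derivative of $\Phi$ in $(g,f)$ has a bounded right inverse at every point of $\mathcal U$, by Lemma \ref{lem_onto}.

First apply the implicit function theorem to $\hat K$-equivariant maps, with $\eps=0$. For all small $\lambda<0$ and $c\geq0$, this gives a solution of $\Phi_{0,\lambda}(g,f)=(0,0,0,-c)$ in $\mathcal U$. Fix $\lambda$ and $c$, and apply the implicit function theorem at this solution to $K$-equivariant maps, with parameter $\eps$. We obtain a continuous family of solitons for $c=0$, and another for some $c>0$.

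Since $\Delta f-|\nabla f|^2=2|\lambda|f$, the maximum principle gives $f\equiv0$ if $c=0$, and the strong maximum principle gives $f<0$ if $c>0$. Finally, multiply the metrics by $|\lambda|$.
\end{proof}

\section{Complete Einstein metrics and expanding solitons}

We first show that the two solutions with $\eps=0$ extend to complete solitons. We then show that each enters an open region from which solutions of (\ref{eq_ODE}) cannot escape.

\subsection{Degenerate solutions on $\fm\times V$}

By $\hat K$-invariance, $g^0=ds^2+a(s)^2g_\fm+b(s)^2g_{\mathbb S^q}$, where $a(0)>0$, $a'(0)=b(0)=0$ and $b'(0)=1$. The eigenvalues of $L$ are $L_1=a'/a$ and $L_2=b'/b$, and (\ref{eq_ODE}) becomes
\begin{equation}\label{eq_model}
L_1'=1-\xi L_1,\qquad L_2'=1-\xi L_2+\frac{q-1}{b^2},\qquad \xi'=1-kL_1^2-qL_2^2 .
\end{equation}
Since $\fm$ is an abelian ideal for $[\cdot,\cdot]_0$, the quantity $\kappa$ is a constant multiple of $b^{-2}$. For any solution of (\ref{eq_ODE}), the endomorphism $Y=\xi L-I$ satisfies
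\begin{equation}\label{eq_Y}
Y'=-\xi Y+\xi r+\xi'L .
\end{equation}

\begin{lemma}\label{lem_model}
Both degenerate solutions exist for all $s>0$, and $\kappa\to0$ as $s\to\infty$. If $f^0\equiv0$, then $L\to I/\sqrt n$. If $f^0<0$, then $\xi\to\infty$ and $Y\to0$.
\end{lemma}

\begin{proof}
Write $f=f^0$. By (\ref{eq_model}), we have $(a^kb^qe^{-f}L_1)'>0$ and $(L_2-L_1)'\geq-\xi(L_2-L_1)$. Hence $L_2>L_1>0$. The equation for $f$ in Lemma \ref{lem_local} persists by analyticity. In terms of $w=-f'$, it gives
\begin{equation}\label{eq_w}
w'+\xi w=-2f,\qquad w''+\xi w'=(1+\tr L^2)w .
\end{equation}
If $f(0)<0$, then $w(0)=0$ and $(q+1)w'(0)=-2f(0)>0$, so $w$ and $w'$ stay positive. In both cases $\xi=\tr L+w>0$ and $b$ is increasing. Away from $s=0$, the functions $L_1$, $L_2$ and $\xi$ are therefore positive, and their derivatives are bounded above. The solutions thus exist for all $s>0$.

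Suppose that $f\equiv0$, so that $\xi=\tr L$. The last equation of (\ref{eq_model}) gives $\xi'\leq1-\xi^2/n$, and the first two give $\xi'\geq n-\xi^2$. Hence $\xi\to\sqrt n$ and $L_1\to1/\sqrt n$. As $L_2>L_1$, we get $b\to\infty$, and then $L_2\to1/\sqrt n$.

Suppose instead that $f(0)<0$. Then $(\tr L)'=\xi'-w'\leq1-(\tr L)^2/n$, so $\tr L$ is bounded for large $s$. Since $w$ is positive and increasing, $f\to-\infty$. If $w$ were bounded, then (\ref{eq_w}) would give $w'\to\infty$, which is absurd. Thus $w\to\infty$ and $\xi\to\infty$. Now (\ref{eq_model}) gives $L\to0$ and $\xi'\to1$. Since $r$ vanishes on $\fm$, equation (\ref{eq_Y}) gives $\xi L_1\to1$. Therefore $L_2>L_1\sim1/s$, and $b\to\infty$. It follows that $r\to0$, and (\ref{eq_Y}) gives $Y\to0$.
\end{proof}

\subsection{Einstein metrics}

\begin{lemma}\label{lem_AH}
Consider a solution of (\ref{eq_ODE}) with $\xi\equiv\tr L$, and put $Z=\sqrt nL-I$. If $|Z|<1/12$ and $\kappa<1/24$ at some $s$, then the solution exists for all larger $s$ and is asymptotically hyperbolic.
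\end{lemma}

\begin{proof}
We compute
\[
\sqrt n\,Z'=-(n+\tr Z)Z-(\tr Z)I+nr .
\]
The endomorphism $Z$ is symmetric for $g_s$, so $|Z|^2=\tr Z^2$. While $|Z|\leq1/12$, we obtain from (\ref{eq_kappa}) and (\ref{eq_decay}) that
\[
|Z|'\leq-\frac{\sqrt n}{2}\big(|Z|-2\kappa\big),\qquad \kappa'\leq-\frac{3}{2\sqrt n}\,\kappa .
\]
Both strict inequalities in the hypothesis are therefore preserved. In particular $L$ is bounded, and the solution exists for all larger $s$. Moreover, $\kappa$ and $|Z|$ decay exponentially. The logarithmic derivative of $e^{-2s/\sqrt n}g_s$ is $2Z/\sqrt n$, so this family converges to an inner product.
\end{proof}

\subsection{Expanding non-Einstein solitons}

\begin{lemma}\label{lem_AC}
If a solution of (\ref{eq_ODE}) satisfies $\xi>\sqrt{48n}$, $|Y|<1/12$ and $\kappa<1/24$ at some $s$, then it exists for all larger $s$ and is asymptotically conical.
\end{lemma}

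\begin{proof}
While the three inequalities hold, $|L|\leq2\sqrt n/\xi$, and so $1/2\leq\xi'\leq1$. By (\ref{eq_kappa}), (\ref{eq_decay}) and (\ref{eq_Y}),
\[
|Y|'\leq-\xi\Big(|Y|-\kappa-\frac{2\sqrt n}{\xi^2}\Big),\qquad \kappa'\leq-\frac{3\xi'}{2\xi}\,\kappa .
\]
Since $2\sqrt n/\xi^2<1/24$, the inequalities are preserved, and the solution exists for all larger $s$. It follows that $\xi/s\to1$, that $\kappa=O(s^{-3/2})$, and then that $|Y|=O(s^{-3/2})$. The logarithmic derivative of $\xi^{-2}g_s$ is $2(Y+(\tr L^2)I)/\xi$, which is integrable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_exist}]
Let $\Sigma$ be the principal orbit $|v|=1/2$. Each family in Lemma \ref{lem_local} induces data $(g_s,L,\xi)$ on $\Sigma$ that are continuous in $\eps$. In the first family $\xi\equiv\tr L$, by Lemma \ref{lem_extend}. By Lemma \ref{lem_model}, the solution of (\ref{eq_ODE}) with $\eps=0$ satisfies the hypotheses of Lemma \ref{lem_AH}, respectively Lemma \ref{lem_AC}, at some finite distance from $\Sigma$. The inequalities in these hypotheses are strict, so they also hold for small $\eps\neq0$. Lemma \ref{lem_extend} completes the proof.
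\end{proof}

\section{$\SU$-invariant Ricci flows}

A compact connected non-abelian group receives a homomorphism from $\SU$ with finite kernel. It therefore suffices to prove Theorem \ref{thm_flow} for non-trivial $\SU$ actions. After translating time, let $g(t)$, $t\in[-1,\infty)$, be a complete Ricci flow that is invariant under such an action. We assume nothing about its curvature until \S5.4.

Write $\Box=\partial_t-\Delta_{g(t)}$. For an action field $X$ and a smooth function $v$, the Bochner formulas give
\begin{equation}\label{eq_Bochner}
\Box|X|^2=-2|\nabla X|^2,\qquad \Box|\nabla v|^2=-2|\nabla^2v|^2+2\langle\nabla v,\nabla\Box v\rangle .
\end{equation}

\subsection{The longest action field}

Let $X_1,X_2,X_3$ be a basis of the action fields with $[X_i,X_{i+1}]=X_{i+2}$, indices being taken modulo $3$. Put $P_{ij}=\langle X_i,X_j\rangle$. Let $\phi^2$ be the largest eigenvalue of $P$, with $\phi\geq0$, and set
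\[
\psi=\log\phi,\qquad u=\tr P .
\]
These functions are invariant, and they do not change if the basis is rotated by an element of $\mathrm{SO}(3)$. We have $\phi^2\leq u\leq3\phi^2$. The zero set of $\phi$ is the fixed point set of the action, which has codimension at least $3$. Its complement is therefore connected and dense.

\begin{lemma}\label{lem_barrier}
We have $\Box u\leq-1$ everywhere. Moreover, near each point $(x,t)$ with $\phi>0$ there is a smooth function $\tilde\psi\leq\psi$ such that, at $(x,t)$:
\begin{enumerate}
\item $\tilde\psi=\psi$ and $\Box\tilde\psi\leq-1/(4\phi^2)$; and
\item there is a unit vector $e$ with $\langle\nabla h,e\rangle=0$ and $\nabla^2h(e,e)=\langle\nabla h,\nabla\tilde\psi\rangle$ for every smooth invariant function $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rotate the basis so that $P(x,t)=\operatorname{diag}(p_1,p_2,p_3)$ with $p_1=\phi^2>0$. At this point,
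\[
|X_1|=|\nabla_{X_2}X_3-\nabla_{X_3}X_2|\leq|X_1|\big(|\nabla X_2|+|\nabla X_3|\big).
\]
Hence $\sum_i|\nabla X_i|^2\geq1/2$, and (\ref{eq_Bochner}) gives $\Box u\leq-1$. This extends to the fixed points by continuity.

Since $\sum_jP_{1j}^2\leq\phi^2P_{11}$, we may take
\[
\tilde\psi=\log|X_1|+\frac12\log\Big(1+\frac{P_{12}^2+P_{13}^2}{P_{11}^2}\Big),\qquad e=\frac{X_1}{|X_1|}.
\]
The second summand vanishes to second order at $(x,t)$. If $X_1h=0$, then
\[
\nabla^2h(X_1,X_1)=-\langle\nabla h,\nabla_{X_1}X_1\rangle=\tfrac12\langle\nabla h,\nabla|X_1|^2\rangle,
\]
which proves the second property.

Let $\omega$ be the restriction to $e^\perp$ of the skew form $\langle\nabla_\cdot X_1,\cdot\rangle$. Then $|\nabla X_1|^2=2\big|\nabla|X_1|\big|^2+|\omega|^2$, so at $(x,t)$ equation (\ref{eq_Bochner}) gives
\[
\Box\tilde\psi=-\frac{|\omega|^2}{p_1}-\frac{|\nabla P_{12}|^2+|\nabla P_{13}|^2}{p_1^2}.
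\]
The bracket relations and the Koszul formula for Killing fields give
\[
X_3P_{12}=p_2-p_1,\qquad X_2P_{13}=p_1-p_3,\qquad 2\omega(X_2,X_3)=p_1-p_2-p_3 .
\]
The vectors $X_2$ and $X_3$ are orthogonal and have length at most $\sqrt{p_1}$. Therefore
\[
\Box\tilde\psi\leq-\frac{(p_1-p_2)^2+(p_1-p_3)^2+\frac12(p_2+p_3-p_1)^2}{p_1^3}\leq-\frac1{4p_1}.
\]
The last step is the Cauchy--Schwarz inequality, as the three expressions in parentheses sum to $p_1$.
\end{proof}

\subsection{Estimates at infinity}

Assume that $M$ is non-compact. To apply the maximum principle we localize with the evolving distance, as in \cite{Per02,Che09}.

Fix $T>0$ and an orbit $\mathcal O$, and let $d(x,t)$ be the $g(t)$-distance from $x$ to $\mathcal O$. By completeness, $d$ is continuous and proper on $M\times[-1,T]$. There is an $r_0>0$ such that $d^2$ is smooth near $\{d\leq r_0\}$. Choose $C_0\geq0$ such that $\psi\leq C_0$ on $\{d\leq r_0\}$ and $\Box d\geq-C_0$ on $\{d=r_0\}$.

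\begin{lemma}\label{lem_dist}
Suppose that $d(x,t)\geq r_0$, and that a smooth function touches $d(\cdot,t)$ from below at $x$. Then $d$ is smooth near $(x,t)$, and at this point
\[
\Box d\geq-C_0+\frac{(\psi-C_0)_+^2}{d}.
\]
\end{lemma}

\begin{proof}
Let $v$ be the touching function, and let $\gamma$ be a unit speed minimizing geodesic from $\mathcal O$ to $x$. Among curves that start on $\mathcal O$ and end near $x$, the geodesic $\gamma$ minimizes the length minus the value of $v$ at the endpoint. The first variation gives $\gamma'=\nabla v$ at $x$, so $\gamma$ is unique. An $\mathcal O$-Jacobi field $J$ that vanishes at $x$ is a null vector of the non-negative second variation. It therefore satisfies the free boundary condition, which gives $J'=0$ at $x$. Hence $J=0$. Thus $x$ is not a cut point of $\mathcal O$, and $d$ is smooth near $(\gamma(s),t)$ for $0<s\leq d(x,t)$.

Applying (\ref{eq_Bochner}) to $|\nabla d|^2=1$ gives $\partial_s\Box d=|\nabla^2d|^2$ along $\gamma$. If $\phi(x,t)>0$, rotate the basis so that $|X_1|=\phi$ at $(x,t)$. As $d$ is invariant, $\nabla_{\gamma'}X_1=\nabla^2d(X_1)$. Hence $\psi(x,t)-C_0\leq\int_{r_0}^{d}|\nabla^2d|\,ds$, and the Cauchy--Schwarz inequality gives the result.
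\end{proof}

In particular, there is a constant $C_1$ with the following property. Wherever a smooth function touches $d^2$ from below, $d^2$ is smooth and
\begin{equation}\label{eq_d2}
\Box d^2\geq-C_1(1+d^2).
\end{equation}
The quadratic term in Lemma \ref{lem_dist} also bounds the growth of the action fields.

\begin{lemma}\label{lem_growth}
There is a constant $C_2$ such that $\psi\leq C_2(1+d)$ on $M\times[0,T]$.
\end{lemma}

\begin{proof}
Fix $\beta>0$ with $\beta^2>1+(C_0+2)/r_0$. For $R>r_0$, define on $\{d<R,\ -1<t\leq T\}$ the functions
\[
z=\frac{T+1}{t+1}+\frac1{R-d}\geq1,\qquad \Psi(d,t)=C_0+\beta\,d\,z .
\]
Their partial derivatives satisfy $\Psi_d\geq\beta z$, $\Psi_t\geq-d\,z\,\Psi_d$ and $\Psi_{dd}\leq2z\Psi_d$.

Suppose that $\psi-\Psi$ is positive somewhere. It then attains a positive maximum, at a point with $d>r_0$. The function $\tilde\psi-\Psi$ has a local maximum at the same point. Since $\Psi_d>0$, Lemma \ref{lem_dist} applies there and gives $\Box d\geq\beta^2d\,z^2-C_0$. Therefore
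\[
0>\Box\tilde\psi\geq\Box\Psi=\Psi_t+\Psi_d\,\Box d-\Psi_{dd}\geq\Psi_d\big(\beta^2d\,z^2-C_0-d\,z-2z\big)>0,
\]
a contradiction. Hence $\psi\leq\Psi$, and we let $R\to\infty$.
\end{proof}

We now construct the function that follows the neck.

\begin{lemma}\label{lem_h}
Let $\sigma:[0,T]\to(0,\infty)$ be smooth. Let $h_0:M\to[-\pi/2,\pi/2]$ be smooth and invariant, with $|h_0|=\pi/2$ outside a compact set. Then there is a smooth invariant solution of
\begin{equation}\label{eq_h}
\Box h=\sigma\sin h\cos h,\qquad h(\cdot,0)=h_0,
\end{equation}
on $M\times[0,T]$, with $|h|\leq\pi/2$ and with $|\nabla h|$ bounded.
\end{lemma}

\begin{proof}
Solve (\ref{eq_h}) on an exhaustion by large smooth invariant domains, with boundary values $h_0$. The solutions are invariant by uniqueness, and they lie between the constant solutions $\pm\pi/2$. By local parabolic estimates, a subsequence converges to a smooth solution on $M\times[0,T]$. By (\ref{eq_Bochner}),
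\begin{equation}\label{eq_gradh}
\Box|\nabla h|^2=-2|\nabla^2h|^2+2\sigma\cos(2h)|\nabla h|^2 .
\end{equation}
Put $\bar\sigma=\max\sigma$. We also have $\Box h^2\leq2\bar\sigma-2|\nabla h|^2$.

For large $R$, let $\chi=1-R^{-1}e^{C_1t}(1+d^2)$. At points of the compact set $\{\chi\geq0\}$ where (\ref{eq_d2}) applies, we have $\Box\chi\leq0$ and $|\nabla\chi|\leq1$. At such points, (\ref{eq_gradh}) and Young's inequality give $\Box(\chi^2|\nabla h|^2)\leq(2\bar\sigma+6)|\nabla h|^2$. Hence
\[
Q=\chi^2|\nabla h|^2+(\bar\sigma+3)\big(h^2-3\bar\sigma t\big)
\]
satisfies $\Box Q<0$ there. At a maximum of $Q$ on $\{\chi\geq0\}$ with $t>0$ and $\chi|\nabla h|\neq0$, a smooth function would touch $d^2$ from below, and we would obtain a contradiction. Therefore $Q\leq\max|\nabla h_0|^2+(\bar\sigma+3)\pi^2/4$, and we let $R\to\infty$.
\end{proof}

\subsection{The neck estimate}

Fix $h_0$ as in Lemma \ref{lem_h}. At time $0$, the functions $\phi\cos h_0$ and $\phi|\nabla h_0|$ have compact support. Let $A,F>0$ solve
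\begin{equation}\label{eq_AF}
(A^2)'=2F^2-\frac14,\qquad F'=-\frac{F}{8A^2},
\end{equation}
with $A(0)>\max\phi\cos h_0$ and $F(0)>\max\phi|\nabla h_0|$. Let $[0,T_*)$ be the maximal interval on which this solution exists.

\begin{lemma}\label{lem_AF}
We have $T_*<\infty$, and $A(t)\to0$ as $t\to T_*$.
\end{lemma}

\begin{proof}
The function $F$ is decreasing, so $A^2$ has bounded derivative. If $T_*=\infty$, then $\int A^{-2}\,dt=\infty$, and so $F\to0$. But then $(A^2)'\to-1/4$, which is impossible. Thus $T_*<\infty$. The limit of $A^2$ at $T_*$ exists, and it is zero by maximality.
\end{proof}

\begin{lemma}\label{lem_neck}
Let $T<T_*$, and let $h$ be given by Lemma \ref{lem_h} with $\sigma=1/(8A^2)$. Then
\[
\phi\cos h\leq A\qquad\text{and}\qquad\phi|\nabla h|\leq F\qquad\text{on }M\times[0,T].
\]
\end{lemma}

\begin{proof}
By (\ref{eq_AF}),
\begin{equation}\label{eq_logAF}
(\log A)'=\frac{F^2}{A^2}-\sigma,\qquad(\log F)'=-\sigma .
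\end{equation}

\textbf{Step 1: Localization.} Let $N>0$ be a constant, to be fixed below independently of $\eps\in(0,1)$. Set
\[
\delta=\eps^2,\qquad\zeta=e^{Nt}(\eps+\eps^3d^2).
\]
Lemma \ref{lem_growth} gives
\begin{equation}\label{eq_zeta1}
\delta\leq\zeta,\qquad\delta\psi\leq2C_2\zeta .
\end{equation}
Take $\eps$ so small that $4\eps e^{NT}\leq1$. Wherever (\ref{eq_d2}) applies, we then have
\begin{equation}\label{eq_zeta2}
\Box\zeta\geq(N-C_1)\zeta,\qquad\delta^{-1}|\nabla\zeta|^2\leq\zeta .
\end{equation}
Consider the continuous functions with values in $[-\infty,\infty)$ given by
\[
w_1=(1-\delta)\psi+\log\frac{\cos h}{A}-\zeta,\qquad w_2=(1-\delta)\psi+\log\frac{|\nabla h|}{F}-\zeta .
\]
For small $\eps$, both are negative at $t=0$. By Lemmas \ref{lem_growth} and \ref{lem_h}, both tend uniformly to $-\infty$ as $d\to\infty$. It suffices to prove that they stay negative, since we may then let $\eps\to0$.

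Suppose that they do not. Let $(x,t)$ be a point at which one of them vanishes, with $t>0$ as small as possible. Then $w_1,w_2\leq0$ up to time $t$, and $\phi(x,t)>0$. In the function $w_i$ that vanishes at $(x,t)$, replace $\psi$ by the function $\tilde\psi$ of Lemma \ref{lem_barrier}, and call the result $\tilde w_i$. Then $\tilde w_i+\zeta$ is smooth and touches $\zeta$ from below. Consequently $\zeta$ is smooth near $(x,t)$, the inequalities (\ref{eq_zeta2}) hold there, and
\begin{equation}\label{eq_max}
\nabla\tilde w_i=0,\qquad\Box\tilde w_i\geq0\qquad\text{at }(x,t).
\end{equation}
All further computations take place at $(x,t)$. The inequality $w_1\leq0$ and (\ref{eq_zeta1}) give
\[
\frac1{4\phi^2}\geq2\sigma\cos^2h\;e^{-2(\zeta+\delta\psi)}\geq2\sigma\cos^2h\;e^{-(2+4C_2)\zeta}.
\]
Also $(1-\delta)e^{-(2+4C_2)\zeta}\geq1-(3+4C_2)\zeta$. Lemma \ref{lem_barrier} therefore gives
\begin{equation}\label{eq_gain}
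(1-\delta)\Box\tilde\psi\leq-2\sigma\cos^2h+C_3\zeta,\qquad C_3:=2(3+4C_2)\max_{[0,T]}\sigma .
\end{equation}
We fix $N=C_1+C_3+2$.

\textbf{Step 2: The case $w_1=0$.} Here $\cos h>0$, and $w_2\leq w_1$ gives $|\nabla h|/\cos h\leq F/A$. By (\ref{eq_h}),
\[
\Box\log\cos h=-\sigma\sin^2h+\frac{|\nabla h|^2}{\cos^2h}\leq-\sigma\sin^2h+\frac{F^2}{A^2}.
\]
Combining this with (\ref{eq_logAF}), (\ref{eq_zeta2}) and (\ref{eq_gain}), we obtain
\[
\Box\tilde w_1\leq\sigma\big(1-\sin^2h-2\cos^2h\big)-2\zeta<0,
\]
which contradicts (\ref{eq_max}).

\textbf{Step 3: The case $w_2=0$.} Here $\nabla h\neq0$. Put $\ell=\log|\nabla h|$ and $\nu=\nabla h/|\nabla h|$, and denote derivatives in the direction $\nu$ by a subscript. By (\ref{eq_gradh}),
\[
\Box\ell=\sigma\cos2h+2|\nabla\ell|^2-\frac{|\nabla^2h|^2}{|\nabla h|^2}.
\]
The row and the column of $\nabla^2h/|\nabla h|$ belonging to $\nu$ both equal $\nabla\ell$. By Lemma \ref{lem_barrier}, the diagonal entry belonging to the unit vector $e\perp\nu$ equals $\tilde\psi_\nu$. Hence
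\[
\frac{|\nabla^2h|^2}{|\nabla h|^2}\geq2|\nabla\ell|^2-\ell_\nu^2+\tilde\psi_\nu^2 .
\]
By (\ref{eq_max}) we have $\ell_\nu=\zeta_\nu-(1-\delta)\tilde\psi_\nu$. Convexity of the square and (\ref{eq_zeta2}) then give
\[
\ell_\nu^2\leq\delta^{-1}\zeta_\nu^2+(1-\delta)\tilde\psi_\nu^2\leq\zeta+\tilde\psi_\nu^2 .
\]
Thus $\Box\ell\leq\sigma\cos2h+\zeta$. Combining this with (\ref{eq_logAF}), (\ref{eq_zeta2}) and (\ref{eq_gain}), we obtain
\[
\Box\tilde w_2\leq\sigma\big(1+\cos2h-2\cos^2h\big)-\zeta=-\zeta<0,
\]
which again contradicts (\ref{eq_max}).
\end{proof}

On the zero set of $h$, Lemma \ref{lem_neck} says that $\phi\leq A$. It remains to keep this set from disappearing. We call an open set $E\subset M$ \emph{wide} if, for all $T,\Lambda>0$, there is a continuous path $p:[0,T]\to M$ with $p(0)\in E$ and $\phi(p(t),t)>\Lambda$ for all $t$.

\begin{corollary}\label{cor_wide}
Let $E_+$ and $E_-$ be disjoint invariant open sets whose union has compact complement. Then $E_+$ and $E_-$ are not both wide.
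\end{corollary}

\begin{proof}
Suppose that both are wide. Choose $h_0$ equal to $\pm\pi/2$ on $E_\pm\setminus\Omega$, where $\Omega$ is compact, and define $A$, $F$ and $T_*$ as above. Take $\Lambda$ larger than $\sup A$ and $\max_\Omega\phi(\cdot,0)$. Let $p_\pm:[0,T_*]\to M$ be the corresponding paths, so that $h_0(p_\pm(0))=\pm\pi/2$.

The complement of the fixed point set is connected. It therefore contains a compact connected set $\Gamma$ that contains both paths. There is a $c>0$ such that $\phi\geq c$ on $\Gamma\times[0,T_*]$.

Let $T<T_*$, and let $h$ be as in Lemma \ref{lem_neck}. Along the paths we have $\phi>A$, so $h(p_\pm(t),t)$ does not vanish for $t\leq T$. Hence $h(\cdot,T)$ takes both signs on $\Gamma$, and it vanishes at some point of $\Gamma$. At that point $c\leq\phi\leq A(T)$. Letting $T\to T_*$ contradicts Lemma \ref{lem_AF}.
\end{proof}

\subsection{Ends and the fundamental group}

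In case (b) of Theorem \ref{thm_flow}, we average $f$ so that it is invariant, and scale so that $-1/2<\lambda\leq0$. By \cite{Zha09}, $|\nabla f|$ grows at most linearly with the distance on every complete gradient Ricci soliton. The vector fields $\nabla f/(1-2\lambda t)$ therefore generate equivariant diffeomorphisms $\varphi_t$ with $\varphi_0=\mathrm{id}$. Then $g(t)=(1-2\lambda t)\varphi_t^*g$ is a complete invariant Ricci flow on $[-1,\infty)$, and the preceding results apply to it.

\begin{lemma}\label{lem_wide}
In both cases of Theorem \ref{thm_flow}, every unbounded open set $E$ with compact boundary is wide.
\end{lemma}

\begin{proof}
It suffices to show that $u(\cdot,0)$ is unbounded on $E$. Indeed, in case (a) the metrics $g(t)$ are uniformly equivalent on $[0,T]$, so we can use constant paths. In case (b) we use $p(t)=\varphi_t^{-1}(p)$, along which $\phi$ is non-decreasing. Suppose then that $u(\cdot,0)\leq m$ on $E$.

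In case (a), put $T=2m+1$. There is an $m'$ such that $u\leq m'$ on $E\times[0,T]$. Let $d_x$ be the $g(t)$-distance from a point $x$. Since the Ricci curvature is bounded, Lemma 8.3 of \cite{Per02} gives $\Box d_x\geq-C$ in the barrier sense on $\{d_x\geq1\}$, with $C$ independent of $x$. Let $\vartheta$ be a smooth non-decreasing function with $\vartheta=0$ on $[0,1/2]$ and $\vartheta(1)=1$. For large $R$, Lemma \ref{lem_barrier} shows that
\[
Q=u+\frac t2-(m'+T)\,\vartheta(d_x/R)
\]
satisfies $\Box Q<0$ in the barrier sense on $\{d_x\leq R\}$. Choose $x$ so far out that this set lies in $E\times[0,T]$. On its parabolic boundary we have $Q\leq m$. The maximum principle gives $T/2\leq Q(x,T)\leq m$, a contradiction.

In case (b), put $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. At $t=0$, the inequality $\Box u\leq-1$ reads $\Delta_fu\geq1-2\lambda u\geq1$. Choose a divergent sequence $x_j\in E$ along which $u$ tends to its limit superior at infinity in $E$. Let $d_j$ be the distance from $x_j$, and let $2R_j$ be the distance from $x_j$ to a fixed point. For large $j$, the ball $B_j=\{d_j\leq R_j\}$ lies in $E$. There are positive numbers $\eps_j\to0$ such that $u\leq u(x_j)+\eps_j$ on $B_j$.

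Use the second variation formula with linearly growing fields, substitute (\ref{eq_soliton}), and integrate by parts. This gives, in the barrier sense on $B_j\setminus\{x_j\}$,
\[
\Delta_fd_j\leq\frac{\dim M-1}{d_j}+\frac{|\lambda|d_j}{3}+\sup_{B_j}|\nabla f| .
\]
Hence $\Delta_fd_j^2\leq CR_j^2$ on $B_j$, with $C$ independent of $j$. The function $u-2\eps_jd_j^2/R_j^2$ has an interior maximum on $B_j$, at which $1\leq2C\eps_j$. This is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flow}]
Since $u\geq0$ and $\Box u\leq-1$ for all time, $M$ is non-compact. Suppose that the complement of some compact set has two unbounded components. Enlarge this set to an invariant compact set. Its complement is then a disjoint union of two unbounded open sets with compact boundaries, and they are invariant because $\SU$ is connected. This contradicts Corollary \ref{cor_wide} and Lemma \ref{lem_wide}. So $M$ has exactly one end.

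For the last statement we may enlarge the compact set, so that $\bar E$ is a manifold with compact smooth boundary. Let $\tilde M\to M$ be the covering that corresponds to the image of $\pi_1(E)$. The action lifts to $\tilde M$ because $\SU$ is simply-connected, and hypothesis (a) or (b) lifts with it. Hence $\tilde M$ has one end. One component of the preimage of $\bar E$ is a copy of $\bar E$, so it is unbounded and has compact boundary. Any other component would also be unbounded, and would give $\tilde M$ a second end. The covering is therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_class}]
The abelian case was treated in \S2, so let $G$ be non-abelian. By Theorem \ref{thm_exist}, condition 1 implies conditions 2 and 3. A complete Einstein metric $g$ on $M$ has $\lambda\leq0$ by Myers' theorem, so the flow $(1-2\lambda t)g$ shows that condition 2 implies condition 4. Finally, if there is no singular orbit, then $M$ or an equivariant double cover of $M$ is $G/H\times\R$. This manifold has two ends, so Theorem \ref{thm_flow} rules out conditions 3 and 4.
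\end{proof}

\end{document}
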